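\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\B}{{\cal B}}
\newcommand{\A}{{\cal A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\poly}{{\rm poly}}
\newcommand{\pf}{\noindent{\bf Proof}: }
\newcommand{\eop}{\hfill$\Box$\par\medskip}

\begin{document}
\title{Weak containment without the approximation property}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the full and reduced cross-sectional $C^*$-algebras of a $C^*$-algebraic bundle over a discrete group may coincide although the bundle lacks the approximation property. This happens for a line bundle over an exact group: we construct an infinite exact Kazhdan group with a $\pm1$-valued $2$-cocycle whose full and reduced twisted group $C^*$-algebras are equal. We also give a non-amenable action of a discrete group on a locally compact space with equal full and reduced crossed products, and a counterexample over every non-exact discrete group.
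\end{abstract}

\noindent{\small 2020 Mathematics Subject Classification: 46L55; 46L05; 20F67; 22D25}

\setcounter{section}{-1}
\section{Introduction}

Exel and Ng proved in [13, 3.9], extending [12], that a $C^*$-algebraic bundle $\B$ with the approximation property satisfies $C^*(\B)=C^*_r(\B)$. They called such a bundle amenable; we use the now customary term {\it weak containment}. For actions, the approximation property has since been identified with amenability in the sense of Anantharaman-Delaroche ([3], [6], [26]; see [1] for bundles).

The converse of their theorem is the weak containment problem. It holds for actions of exact groups on commutative $C^*$-algebras, by Matsumura [21] and Buss, Echterhoff and Willett [6]. It holds for uniform Roe algebras, by recent work of Fu, Li and Zhang [14] (see also [9]). It fails for an action of the connected group $PSL(2,\C)$ on the compact operators [6]. It also fails for the \'etale groupoids of Willett [27] and of Alekseev and Finn-Sell [2], but these do not come from partial actions of discrete groups [8]. For discrete groups the problem is recorded as open in [7].

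The main objective of this paper is to solve it in the negative, already for bundles with one-dimensional fibres. We construct an infinite, torsion-free, exact group $\Gamma$ with property (T) and a cocycle $\sigma$ with values $\pm1$ such that
$$C^*(\Gamma,\sigma)=C^*_r(\Gamma,\sigma)$$
(Theorem \ref{main}). It follows that commutativity cannot be dropped from the theorem of [21] and [6], even for discrete groups. We show that exactness cannot be dropped either (Theorem \ref{comm}).

In the first section, we fix notation and collect some facts about hyperbolic groups.

In section 2, we add random relations to a twisted hyperbolic group so as to bring the full norm of one given element close to its reduced norm. The relations rewrite a high power of the element as a combination of polynomials of Rudin--Shapiro type, whose norm is small in every representation.

In section 3, we show that these relations do not make the group collapse. They lie just below the critical density $1/2$ of Gromov's theory of random groups. We adapt Ollivier's counting of relators by multiplicity [22], and Ol'shanskii's systems of cuts and contiguity diagrams [24].

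In section 4, we pass to the limit and show that exactness survives.

In the final section, which is independent of sections 2--4, we consider two special cases: actions on locally compact spaces, and bundles over non-exact groups. The space in Theorem \ref{comm} is not compact, and we do not decide whether a compact one exists.

\section{Preliminary and basic results}

All groups are discrete. A bundle $\B$ over $G$ has the {\it approximation property} if there are nets of finitely supported functions $\alpha_i,\beta_i:G\to B_e$, bounded in the Hilbert module $\ell^2(G;B_e)$, such that $\sum_t\alpha_i(t)^*b\,\beta_i(s^{-1}t)\to b$ for all $s\in G$ and $b\in B_s$. For a line bundle, this makes the constant function $1$ a bounded pointwise limit of coefficients of the regular representation. Hence $G$ is then amenable.

A {\it signed presentation} is a presentation $G=\langle S\mid{\cal R}\rangle$ whose $2$-complex is aspherical, together with a map $\sigma:{\cal R}\to\{\pm1\}$. Such a group is torsion-free. Let $F(S)$ be the free group and $N_0$ the kernel of $F(S)\to G$. By asphericity, $N_0/[F(S),N_0]$ is free abelian on $\cal R$, so $\sigma$ extends to a conjugation invariant character of $N_0$. Therefore the $*$-algebra $\C[G,\sigma]$ generated by unitaries $u_s$ ($s\in S$) subject to $u_R=\sigma(R)$ ($R\in\cal R$) is the twisted group algebra of a $\pm1$-valued cocycle, which we also call $\sigma$. Here $u_w$ is the product along the word $w$.

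We write $\|\cdot\|_{\max}$, $\|\cdot\|_r$ and $\|\cdot\|_2$ for the full, reduced and $\ell^2$ norms. Enlarging a signed presentation induces a $*$-homomorphism, which is contractive for the full norms. We call a signed presentation {\it good} if it is finite and $G$ is hyperbolic.

A graph is $\delta$-hyperbolic ($\delta\geq1$ an integer) if its geodesic triangles are $\delta$-thin. The Gromov product then satisfies $(x|z)\geq\min\{(x|y),(y|z)\}-\delta$. We need the following facts.
\begin{enumerate}
\item[(H1)] A path of length $n\geq 1$ passes within $\delta\log_2n+1$ of each point of a geodesic with the same ends [4, III.H.1.6].
\item[(H2)] A finite presentation defines a hyperbolic group if and only if null words of length $n$ have area at most $Cn$ for some $C$. Then $\delta$ is bounded by a polynomial in $C$ and the maximal length of a relator (see [4, III.H.2.9] and its proof).
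\item[(H3)] In a hyperbolic group, the lexicographically least geodesic words, which we call {\it normal forms}, are recognised by a finite automaton [11, 3.4.5]. Subwords of normal forms are normal forms.
\item[(H4)] In a hyperbolic group, $\|\lambda(f)\|\leq C(1+n)^C\|f\|_2$ for $f$ supported in the ball $B(n)$ [16].
\item[(H5)] In a torsion-free hyperbolic group, centralisers of non-trivial elements are cyclic, and there is $c>0$ with $|g^n|\geq c|n|$ for all $g\neq1$ and all $n$ [4, III.$\Gamma$.3].
\end{enumerate}

A class of finite graphs is {\it hyperfinite} if for each $\eta>0$ there is $K$ such that every member $\Lambda$ falls into components with at most $K$ vertices after at most $\eta|\Lambda|$ vertices are deleted. Here $|\Lambda|$ is the number of vertices. In bounded degree one may equally delete edges. Planar graphs form a hyperfinite class [19]. A finitely generated group is exact if and only if the finite subgraphs of its Cayley graph form a hyperfinite class, since both conditions are equivalent to property A ([10], [5, Chapter 5]). Hyperbolic groups are exact [5, Chapter 5].

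We end this section with a form of Gromov's approximation by trees. Put $\delta_0=3\delta$. A {\it band} of a geodesic polygon is a pair of segments $p,p'$ of its sides, of the same length and with ends at vertices of the graph, running in opposite senses around the polygon, such that $d(p(s),p'(s))\leq\delta_0$ for all $s$.

\begin{lemma}\label{poly}
A geodesic $n$-gon in a $\delta$-hyperbolic graph has at most $2n$ bands which do not overlap or cross, and which cover all of its perimeter except for a length of at most $(4\delta+8)n$.
\end{lemma}
\pf Let $x_0,\dots,x_n=x_0$ be the corners, take Gromov products at $x_0$, and put $h_i=(x_i|x_{i+1})$. Define a height function on the polygon which, along $[x_i,x_{i+1}]$, falls at unit speed from $d(x_0,x_i)$ to $h_i$ and then rises to $d(x_0,x_{i+1})$.

For $h>0$, pair the two ends of each arc on which the height is at least $h$. If the corners in this arc are $x_i,\dots,x_j$, its ends are $\delta$-close to the points at distance $h$ from $x_0$ on $[x_0,x_i]$ and $[x_0,x_j]$. So they are $3\delta$-close when the {\it deficit} $\max\{0,h-(x_i|x_j)\}$ vanishes.

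Now let $h$ decrease. Arcs appear with deficit $0$, and positive deficits decrease at unit speed. When two arcs merge, the total deficit grows by at most $2\delta$, and there are at most $n$ mergers. Thus the pairs with positive deficit account for a length of at most $4\delta n$. At most $2n$ index pairs $(i,j)$ occur, and each gives one band. Rounding to integer heights loses at most $8n$ more.
\eop

\section{Relations which control the full norm}

The next statement is our inductive step. Its proof ends in section 4.

\begin{proposition}\label{step}
Let $(G,\sigma)$ have a good signed presentation with generating set $S$. Let $x\in\C[G,\sigma]$ be self-adjoint, let $\tau>\|x\|_r$ and $\eta>0$, and let $\Phi\subseteq G$ be finite. Then the presentation can be enlarged to a good one, defining $(G',\sigma')$, such that:
\par\noindent(a) $\|x\|_{\max}\leq\tau$ in $\C[G',\sigma']$;
\par\noindent(b) the map $G\to G'$ is injective on $\Phi$;
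\par\noindent(c) every finite subgraph $\Lambda$ of the Cayley graph of $G'$ with labels in $S$ becomes liftable after at most $\eta|\Lambda|$ edges are deleted.
\end{proposition}

Here a graph is {\it liftable} if the label of each of its closed paths is trivial in $G$. Its components then embed, with their labels, in the Cayley graph of $G$.

We may assume $x\neq0$. Let $y=x^m$, let $f:G\to[0,\infty)$ be the modulus of the coefficients of $y$, and let $\rho=\|\lambda(f)\|$. As $\|f\|_2\leq\|x\|_r^m$, (H4) allows us to fix $m$ and $\epsilon>0$ with
\begin{equation}\label{rho}
4^\epsilon\rho<\tau^m.
\end{equation}
Adding generators together with their defining relators, we may assume that $f$ is supported in $B(1)$. Put $c_0=\log_2(2|S|)$ and fix an integer $d\geq\max\{2,c_0/\epsilon\}$.

A small constant $\kappa$ and a large integer $k$ will be fixed in section 3, in terms of $c_0$, $d$ and $\epsilon$ only. The integer $r$ is chosen last and is as large as we need. The symbols $O(\cdot)$ and $\poly(r)$ denote bounds whose constants and degrees are independent of $r$.

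\begin{lemma}\label{dec}
There is a family of at most $\poly(r)$ elements $y_\alpha=\sum_{w\in W_\alpha}\varepsilon_\alpha(w)u_w$, with $\varepsilon_\alpha(w)=\pm1$, having the following properties.
\par\noindent(a) $W_\alpha$ consists of $2^{n_\alpha}$ normal forms of length at most $r$. It is the set of all concatenations $p_1\cdots p_k$ with $p_j\in W_{\alpha,j}$, where the words of $W_{\alpha,j}$ have a common length, at most $\lceil r/k\rceil$.
\par\noindent(b) In every representation $\pi$,
$$\|\pi(y^r)\|\leq\poly(r)\,\rho^r\big(1+\max_\alpha2^{-n_\alpha/2}\|\pi(y_\alpha)\|\big).$$
\end{lemma}
\pf Cut each normal form $w$ of length at most $r$ into {\it blocks} $p_1,\dots,p_k$ of length at most $\lceil r/k\rceil$, at positions depending only on the length of $w$. Applying (H1) $k-1$ times, we find $D=O(\log r)$ such that every path of length at most $r$ from $1$ to $w$ passes within $D$ of the cut points, in order. Put
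$$F(p)=\sum_{n=0}^r\rho^{-n}\sum_{a,b\in B(D)}f^{*n}(a^{-1}pb).$$
Splitting paths at these passages gives
$$f^{*r}(w)\leq\rho^rF(p_1)\cdots F(p_k),$$
and $f^{*r}$ dominates the coefficients of $y^r$. Moreover, $\|F\|_2\leq(r+1)|B(D)|^2\leq\poly(r)$, and the non-zero values of $F$ are at least $e^{-O(r)}$.

Discard the words for which some $F(p_j)$ vanishes. Sort the others by their length, by the states of the automaton of (H3) at the ends of the blocks, and by the integers $\lceil\log_2F(p_j)\rceil$. There are $\poly(r)$ classes, and each is a full product $W_1\cdots W_k$. Split each factor into $O(r)$ sets whose cardinalities are powers of $2$.

On each resulting product $W$, the coefficients of $y^r$ are bounded by $\beta=\rho^r\prod_j\max_{W_j}F$, and $\beta|W|^{1/2}\leq\rho^r(2\|F\|_2)^k$. Write their real and imaginary parts as $\beta\sum_{l=1}^{r^2}\pm2^{-l}$, up to an error $\beta2^{-r^2}$. The resulting choices of signs are the $y_\alpha$. As $|W|\leq2^{c_0r}$, the errors are absorbed by the term $1$ in (b).
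\eop

We now define the new relations. For each $\alpha$ with $n_\alpha>\epsilon r+d$, write $n_\alpha=\mu_\alpha+d\nu_\alpha$ with positive integers satisfying $\epsilon r\leq\mu_\alpha<\epsilon r+d$. Note that $\nu_\alpha\leq\epsilon r$. Choose a bijection
$$W_\alpha\longrightarrow\{1,\dots,2^{\mu_\alpha}\}\times({\mathbb F}_2^{\nu_\alpha})^d,\qquad w\mapsto(b,v_1,\dots,v_d),$$
uniformly at random, independently for different $\alpha$. We call the pair $(\alpha,b)$ a {\it batch}.

For each batch, each $j\leq d$ and each $v\in{\mathbb F}_2^{\nu_\alpha}$, let the {\it letter} $t(\alpha,b,j,v)$ be a product of $r$ distinct new generators, which occur in no other letter. For each $w\in W_\alpha$, add the relator
\begin{equation}\label{rel}
t(\alpha,b,1,v_1)\cdots t(\alpha,b,d,v_d)\,w^{-1}
\quad\mbox{with sign}\quad\varepsilon_\alpha(w)\prod_{j<d}(-1)^{v_j\cdot v_{j+1}}.
\end{equation}
Call the product of the letters its {\it new side} and $w$ its {\it old side}. Let $G'$ be the group so presented. It has $2^{O(r)}$ generators.

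\begin{lemma}\label{norm}
For large $r$, every family of unitaries satisfying the old and new signed relations gives a representation $\pi$ with $\|\pi(x)\|\leq\tau$.
\end{lemma}
\pf Let $\alpha$ be as above, put $q=2^{\nu_\alpha}$, and let ${\sf H}=((-1)^{v\cdot v'})$ be the $q\times q$ Hadamard matrix, of norm $q^{1/2}$. Fix a batch and let $D_j$ be the diagonal unitary with entries $\pi(u_{t(\alpha,b,j,v)})$. By (\ref{rel}), the batch contributes to $\pi(y_\alpha)$ the sum of all entries of
$$D_1{\sf H}D_2{\sf H}\cdots{\sf H}D_d.$$
This sum has norm at most $q\cdot q^{(d-1)/2}$. Adding over the batches,
$$\|\pi(y_\alpha)\|\leq2^{(n_\alpha+\mu_\alpha+\nu_\alpha)/2}\leq2^{\epsilon r+d}\,2^{n_\alpha/2}.$$
The final bound is trivial when $n_\alpha\leq\epsilon r+d$. So Lemma \ref{dec} and (\ref{rho}) give $\|\pi(x)\|^{mr}\leq\poly(r)(2^\epsilon\rho)^r\leq\tau^{mr}$.
\eop

\section{Diagrams over the new presentation}

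Let $H$ be the free product of $G$ with the free group on the new generators, and let $Y$ be its Cayley graph. It consists of copies of the Cayley graph of $G$ joined by {\it new edges}, each of which separates $Y$. Hence $Y$ is $\delta$-hyperbolic, and $H$ has a linear isoperimetric inequality, with constants independent of $r$. All cyclic permutations of the relators (\ref{rel}) are geodesic in $Y$. Let $X\subseteq X'$ be the presentation complexes of $H$ and $G'$. Note that $X$ is aspherical.

A {\it diagram} is a map from a disc to $X'$ such that finitely many disjoint interior discs, the {\it faces}, are mapped onto new $2$-cells by their characteristic maps, and the remaining surface $\Sigma$ is mapped into $X$. We write $E$ for the number of faces, and we assume that the boundary reads a geodesic word $u$ of $H$, possibly empty. Every map of a disc with this boundary is homotopic, relative to the boundary, to a diagram.

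A {\it dipole} consists of two faces carrying the same relator with opposite orientations, and an arc in $\Sigma$ which joins corresponding vertices and whose label is trivial in $H$. A homotopy supported near a dipole removes its two faces. So every diagram is homotopic to a {\it reduced} one, that is, one without dipoles.

Suppose $E\geq1$. A {\it cut system} is a finite graph in $\Sigma$ whose union with $\partial\Sigma$ is connected, whose vertices are mapped to the base point, and whose edges read geodesic words. Allowing homotopies of the map relative to $\partial\Sigma$, choose one of least total length. We may delete superfluous edges and merge edges at interior vertices of degree two. The system then becomes a tree with fewer than $2E$ edges when the boundary circles are collapsed.

Cutting $\Sigma$ along the system gives a disc, whose boundary lifts to a geodesic polygon in $Y$ with at most $9E$ sides. We fix its bands by Lemma \ref{poly}. There are at most $18E$ of them, and they leave a length $O(E)$ uncovered.

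\begin{lemma}\label{cut}
Suppose that a band of length greater than $2\delta_0$ has a segment $p$ on the cut system. Then its other segment $p'$ lies on the opposite side of the same edge, and some simple closed curve in $\Sigma$, with label of length at most $3\delta_0$, encloses a face.
\end{lemma}
\pf If $p$ and $p'$ have disjoint interiors in $\Sigma$, replace $p$ by the two chords joining its ends to those of $p'$. This preserves connectedness and shortens the system, which is impossible.

So $p$ and $p'$ lie on the two sides of one edge, and the band pairs the parameter $s$ on that edge with $s+c$ for some $c$. If $|c|>2\delta_0$, the first argument applies to a sub-band of length $2\delta_0+1$. Otherwise a chord and a piece of the edge of length $|c|$ form a simple closed curve. It separates the two halves of the tree, and each half contains a boundary circle, so it encloses a face.
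\eop

\begin{proposition}\label{iso}
For suitable $\kappa$ and $k$ and all large $r$, the bijections can be chosen so that, in every reduced diagram with $E\geq1$ faces, the bands joining faces to the outer boundary have total length at least $\kappa rE$.
\end{proposition}
\pf Take $\kappa\leq1/4$ with $27c_0d\kappa\leq\epsilon/(16d)$, and then $k$ with $144c_0/(\kappa k)\leq\epsilon/(32d)$. We extract from a counterexample a configuration of bounded size, and show that such configurations are improbable.

\medskip\noindent{\it Step 1: a bounded configuration.}
In a counterexample, by Lemma \ref{cut}, the bands from face to face cover the boundaries of the faces except for a length $\kappa rE+O(E)\leq2\kappa rE$. These bands are the edges of a planar graph whose vertices are the faces.

Delete the at most $\kappa E$ faces of degree greater than $36/\kappa$. Delete at most $\kappa E$ further faces so that all components have at most $K$ faces, where $K$ depends only on $\kappa$. At least $E/2$ faces remain, and the uncovered length on them is at most $2\kappa rE+2\kappa(d+1)rE$. Hence some component has $e\leq K$ faces, at most $18e/\kappa$ bands, and uncovered length at most $8d\kappa re$. We keep only this component.

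Suppose that a new edge lies on one segment of a band, further than $\delta_0$ from its ends. Since the edge separates $Y$, the other segment crosses it too, in the same direction. We say that these two edges of faces are {\it matched}. Their faces have opposite orientations. As the diagram is reduced, {\it matched edges belong to different relators}.

Separation also shows that the part of a band along the old sides consists, up to a length $O(1)$, of at most two {\it old bands}. These have both segments on old sides and in a single copy of the Cayley graph of $G$. Let $w(s)$ denote the prefix of $w$ of length $s$. An old band between old sides $w$ and $w'$ yields $g\in G$ with
\begin{equation}\label{band}
d\big(w(s),\,g\,w'(s')\big)\leq\delta_0
\end{equation}
for all $s$ in an interval. Here either $s'=s+c$ (a {\it direct} band) or $s'=c-s$ (a {\it reverse} band).

Suppose that both segments belong to the same relator. If the band is direct, then $g\neq1$, for otherwise there is a dipole. If it is reverse, we split it at $s=c/2$ when necessary, so that the two segments of each part occupy disjoint positions in $w$.

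There are now at most $72e/\kappa$ old bands. Let $U$ be the number of unmatched new edges plus the number of old edges outside the old bands. For large $r$,
\begin{equation}\label{U}
U\leq9d\kappa re.
\end{equation}

Number the distinct relators which occur so that their multiplicities satisfy $m_1\geq m_2\geq\cdots$. Then $\sum m_i=e$. Write $\alpha_i,n_i,\mu_i,\nu_i$ for the parameters of the $i$-th relator. The {\it type} of the configuration records:
\begin{enumerate}
\item[i.] the number $i$ attached to each face, and the indices $\alpha_i$;
\item[ii.] which relators share a batch, and which of their letters agree;
\item[iii.] the positions and directions of the old bands.
\end{enumerate}
There are $\poly(r)$ types. A {\it candidate} for a type is a list of triples $(w_i,b_i,v_i)$, with $w_i\in W_{\alpha_i}$ and $(b_i,v_i)$ in the target of the bijection, which satisfies (ii) and the conditions (\ref{band}), with $g\neq1$ where required. This notion does not involve the random choices.

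\medskip\noindent{\it Step 2: counting new sides.}
Call a relator a {\it leader} if it is the first in its batch. Call one of its letters {\it fresh} if it occurs in no earlier relator. Given the earlier triples of a candidate, there are at most $2^{\xi_i}$ choices for $(b_i,v_i)$, where $\xi_i$ is $\nu_i$ times the number of fresh letters, plus $\mu_i$ if $i$ is a leader.

Of two matched edges, at most one lies in a fresh letter. Give each new edge the weight $\nu_i/r\leq c_0$, which is the same for matched edges. We see that the fresh letters contribute at most $\frac12\sum m_id\nu_i+c_0U$ to $\sum m_i\xi_i$.

Next consider a batch with $e'$ faces, of which $m'$ carry the leader, and with $U'$ unmatched new edges. Every other relator of the batch differs from the leader in at least one letter. Hence $drm'\leq(d-1)r(e'-m')+U'$, which gives
$$m'\leq\Big(\frac12-\frac1{4d}\Big)e'+\frac{U'}r.$$
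Multiply by $\mu_i\in[\epsilon r,c_0r]$ and add over the batches. Altogether,
\begin{equation}\label{new}
\sum m_i\xi_i\leq\frac12\sum m_in_i-\frac{\epsilon re}{4d}+2c_0U.
\end{equation}

\medskip\noindent{\it Step 3: counting old sides.}
For a segment $I$ of the old side of a face with index $\alpha$, let $h(I)$ be the sum of $\log_2|W_{\alpha,j}|$ over the blocks contained in $I$. There are at most $2^{h(I)+2c_0\lceil r/k\rceil}$ possible subwords at $I$. The values of $h$ on non-overlapping segments of one face add up to at most $n_\alpha$.

Call an old band {\it periodic} if it is direct, both segments belong to the same relator, and $|c|<\sqrt r$. In any other old band, one segment is {\it early} and the other {\it late}; we compare first the numbers of the relators and then the positions. Fix a face carrying the $i$-th relator. Given $w_1,\dots,w_{i-1}$, choose $w_i$ from left to right along that face. Recall that a subword is determined by the group element it represents.
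\begin{enumerate}
\item[i.] An edge outside the old bands has at most $2^{c_0}$ possible labels.
\item[ii.] A late segment has $2^{O(\sqrt r)}$ possibilities. Indeed, cut it into $O(\sqrt r)$ pieces of length at most $\sqrt r$. The partner of each piece is already known when we reach it, so (\ref{band}) leaves at most $|B(\delta_0)|^2$ choices for the piece.
\item[iii.] An early segment $I$ with partner $I'$ has at most
$$|B(\delta_0)|^2\,2^{\min\{h(I),h(I')\}+2c_0\lceil r/k\rceil}$$
possibilities, again by (\ref{band}).
\item[iv.] A segment $p$ of a periodic band has $2^{O(\sqrt r)}$ possibilities. Indeed, the conjugates $w(s)^{-1}gw(s)$ at its two ends are non-trivial elements $a,a'$ of $B(\sqrt r+\delta_0)$, and $p^{-1}ap=a'$. By (H5), each pair $(a,a')$ allows $O(r)$ solutions $p$ of length at most $r$.
\end{enumerate}
Let $2^{\zeta_i}$ be the least of the resulting bounds over the faces carrying the $i$-th relator. Add the logarithms of the bounds over all faces, and use $\min\{h(I),h(I')\}\leq\frac12(h(I)+h(I'))$. This gives
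\begin{equation}\label{old}
\sum m_i\zeta_i\leq\frac12\sum m_in_i+c_0U+\frac{144c_0re}{\kappa k}+O(\sqrt r).
\end{equation}

\medskip\noindent{\it Step 4: the probability.}
The numbers $\xi_i$ and $\zeta_i$ depend only on the type. By (\ref{U}), (\ref{new}), (\ref{old}) and the choice of constants, for large $r$ the type of our configuration satisfies
$$\sum m_i(\xi_i+\zeta_i-n_i)\leq-\epsilon re/(8d).$$
The left side is a combination of the partial sums $\sum_{i\leq l}(\xi_i+\zeta_i-n_i)$, with non-negative weights $m_l-m_{l+1}$ whose total is $m_1\leq e$. So for some $l$,
\begin{equation}\label{neg}
\sum_{i\leq l}(\xi_i+\zeta_i-n_i)\leq-\epsilon r/(8d).
\end{equation}
Now fix any type and any $l$ satisfying (\ref{neg}). At most $2^{\sum_{i\leq l}(\xi_i+\zeta_i)}$ lists of $l$ triples begin a candidate. Each such list agrees with the random bijections with probability at most $\prod_{i\leq l}2^{1-n_i}$. Therefore a counterexample exists with probability at most $\poly(r)2^{-\epsilon r/(8d)}$, which tends to $0$.
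\eop

From now on the bijections are chosen in this way.

\begin{corollary}\label{good}
The new presentation is good, and the Cayley graph of $G'$ is $\delta'$-hyperbolic with $\delta'\leq\poly(r)$. No non-trivial element of $H$ of length less than $\kappa r$ is trivial in $G'$.
\end{corollary}
\pf Every reduced diagram satisfies $|u|\geq\kappa rE$. This proves the last statement. Taking $u$ empty, we see that every $2$-sphere in $X'$ is homotopic into $X$. Thus $X'$ is aspherical.

The curve in Lemma \ref{cut} would bound a reduced diagram violating the same inequality. So in a reduced diagram all bands on the cut system have length at most $2\delta_0$, and the system has length $O(E)$. The polygon therefore has perimeter at most $|u|+(d+1)rE+O(E)=O(|u|)$. Filling it in $X$ shows that $u$ has area $O(|u|)$, and (H2) applies.
\eop

Together with Lemma \ref{norm}, this proves parts (a) and (b) of Proposition \ref{step}.

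\section{Exactness and the main theorem}

For a set $A$ of vertices of a graph $\Lambda$, let $\partial A$ be the set of edges leaving $A$. We identify $A$ with the subgraph of $\Lambda$ it induces. Part (c) of Proposition \ref{step} follows from the next lemma by removing the sets $A$ one after another. The proof uses two known devices: the extraction of sublinear expanders, due to Koml\'os and Szemer\'edi, and the existence of a congested core in a hyperbolic graph, due to Chepoi, Dragan and Vax\`es.

\begin{lemma}\label{lift}
For large $r$, every non-empty finite subgraph $\Lambda$ of the Cayley graph of $G'$ with labels in $S$ contains a non-empty liftable set $A$ with $|\partial A|\leq\eta|A|$.
\end{lemma}
\pf Suppose that $\Lambda$ contains no such set.

\medskip\noindent{\it Step 1: an expander.}
Put $\phi(n)=\frac\eta4(1+\frac1{1+\log n})$. Let $V$ be a minimal non-empty subset of $\Lambda$ with $|\partial V|\leq\phi(|V|)|V|$, and put $L=1+\log|V|$. Then $V$ is not liftable. For a non-empty proper subset $A$ of $V$, let $e(A)$ be the number of edges from $A$ to $V\setminus A$. Minimality, applied to $V\setminus A$, gives
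$$2e(A)=|\partial A|+|\partial(V\setminus A)|-|\partial V|\geq|\partial A|-\phi(|V|)|A|.$$
It follows that
$$e(A)\geq\frac{\eta\log2}{8L^2}|A|\ \mbox{ if }|A|\leq|V|/2,\qquad e(A)\geq\frac\eta4|A|\ \mbox{ if $A$ is liftable}.$$

Let $P$ be the random walk on $V$ which crosses each incident edge with probability $1/(4|S|)$ and otherwise stays put. It is a positive self-adjoint operator. By Cheeger's inequality, there is $C$ independent of $r$ such that
\begin{equation}\label{mix}
\frac1{2|V|}\leq P^T(x,x')\leq\frac2{|V|}\qquad(x,x'\in V;\ T\geq CL^5).
\end{equation}

Let $N$ be the kernel of $H\to G'$. Let $\tilde V\subseteq Y$ be the preimage of $V$, and let $\tilde P$ be the lifted walk. Since $G$ is exact, each finite subset $A$ of $\tilde V$ splits into connected pieces of size $O(1)$ after at most $\eta|A|/16$ edges are deleted. By Corollary \ref{good}, each piece projects isomorphically onto a liftable subset of $V$. So at least $\eta|A|/8$ edges of $\tilde V$ leave $A$. Hence $\|\tilde P\|\leq\theta$ for some $\theta\in(0,1)$ independent of $r$.

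\medskip\noindent{\it Step 2: $L\leq\poly(r)$.}
Let $o\in G'$ minimise $\sum_{x\in V}d(o,x)$. For each $x\in V$, at least a quarter of the points $x'\in V$ satisfy $(x|x')_o\leq2\delta'$. Otherwise, moving $o$ a distance $2\delta'$ towards $x$ would decrease the sum.

Take $T=\lceil CL^5\rceil$. By (\ref{mix}) and (H1), the stationary walk of length $T$ visits the ball of radius $3\delta'+\delta'\log_2T+1$ about $o$ with probability at least $1/8$. So $|V|$ is at most $8(T+1)$ times the size of this ball. The Cayley graph has degree $2^{O(r)}$, whence $L\leq\poly(r)\log(T+1)$. This proves the claim.

\medskip\noindent{\it Step 3: counting closed walks.}
Now choose $T\leq\poly(r)$ with $T\geq2CL^5$ and $|V|\theta^{T/2}\leq\theta^r$. The closed walks of length $T$ in $V$ have total weight ${\rm Tr}\,P^T\geq1$. Those whose label is trivial in $G$ have weight at most $|V|\theta^T\leq\theta^r$. We show that the others also have small weight.

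By (\ref{mix}), $V$ has diameter at most $T$. So $\pi_1(V)$ is generated by $O(|V|)$ loops of length at most $2T+1$, and each of them bounds a diagram with $\poly(r)$ faces. Let $\cal F$ be the set of new $2$-cells of the universal cover of $X'$ used by these diagrams. Then $|{\cal F}|\leq\poly(r)|V|$. Every closed walk in $V$ bounds a diagram whose faces lie over $\cal F$, and this remains true when dipoles are cancelled.

If the label of the walk is non-trivial in $G$, such a reduced diagram has a face. By Proposition \ref{iso}, some band of length at least $\kappa r/18$ joins a face to the geodesic form of the label. After trimming by $O(1)$, the band lies in one copy of the Cayley graph of $G$. By (H1), the lifted walk passes within $O(\log r)$ of both ends of the segment on the face. The balls of this radius in $G$ have $\poly(r)$ elements.

We conclude that there is an $N$-invariant set of pairs $(\tilde z,\tilde z')$ in $\tilde V$, consisting of at most $\poly(r)|V|$ orbits, with the following properties. Each pair satisfies $d(\tilde z,\tilde z')\geq\kappa r/20$, and the lift of every closed walk of length $T$ with non-trivial label visits both points of some pair, in order.

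Fix an orbit, and fix the two times of visit, with difference $n\geq\kappa r/20$. Let $z,z'$ be the images of $\tilde z,\tilde z'$ in $V$. The corresponding closed walks have weight
$$\tilde P^n(\tilde z,\tilde z')\,P^{T-n}(z',z)\leq2\theta^{\kappa r/20}/|V|.$$
Here we use (\ref{mix}) if $n\leq T/2$, and $\theta^n\leq\theta^r/|V|$ if $n>T/2$. Adding up gives $1\leq\theta^r+\poly(r)\theta^{\kappa r/20}$, which is false for large $r$.
\eop

We can now prove the main result of this paper.

\begin{theorem}\label{main}
There are an infinite, finitely generated, torsion-free, exact group $\Gamma$ with property (T) and a $2$-cocycle $\sigma:\Gamma\times\Gamma\to\{\pm1\}$ such that the canonical map $C^*(\Gamma,\sigma)\to C^*_r(\Gamma,\sigma)$ is an isomorphism. The associated line bundle has weak containment but not the approximation property.
\end{theorem}
\pf Let $G_0=\langle S_0\mid{\cal R}_0\rangle$ be an infinite hyperbolic group with property (T) and a finite aspherical presentation. Random groups at densities between $1/3$ and $1/2$ provide such examples, by theorems of Gromov and \.Zuk (see [23], [18]). Give all relators the sign $+1$ and fix $g_0\neq1$ in $G_0$. Let $x_1,x_2,\dots$ list the self-adjoint elements of ${\mathbb Q}(i)[G_0]$, each infinitely often.

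Suppose that $(G_{n-1},\sigma_{n-1})$ has been constructed. Let $\tau_n$ be the reduced norm of $x_n$ there. Choose $\xi_n\in\C[G_{n-1},\sigma_{n-1}]$ with $\|\xi_n\|_2=1$ and $\|x_n\xi_n\|_2>\tau_n-1/n$. Apply Proposition \ref{step} to $x_n$, with $\tau=\tau_n+1/n$ and $\eta=2^{-n}$. Take for $\Phi$ a finite set containing $1$, the image of $g_0$, and the supports of the images of $\xi_j$ and $x_j\xi_j$ for all $j\leq n$. Call the result $(G_n,\sigma_n)$.

The union of these presentations is a signed presentation of a group $G_\infty$, with cocycle $\sigma$. Let $\Gamma$ be the image of $G_0$ in $G_\infty$. It is torsion-free and non-trivial, hence infinite. It inherits property (T), so it is not amenable.

The $\ell^2$-norms of $\xi_n$ and $x_n\xi_n$ are unchanged in the limit. Therefore, in $\C[G_\infty,\sigma]$,
$$\|x_n\|_{\max}\leq\tau_n+1/n\leq\|x_n\|_r+2/n.$$
Both norms restrict to the corresponding norms of $\C[\Gamma,\sigma]$, as one sees by inducing representations. By density and the $C^*$-identity, they coincide on $\C[\Gamma,\sigma]$.

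It remains to prove exactness. Fix $n_0$, and let $\Lambda$ be a finite subgraph of the Cayley graph of $\Gamma$ with respect to $S_0$. Its components embed in the Cayley graph of $G_n$ for some $n\geq n_0$. Apply Proposition \ref{step}(c) repeatedly. After at most $2^{-n_0}|\Lambda|$ edges have been deleted, all components embed in the Cayley graph of the exact group $G_{n_0}$. Hence the graphs $\Lambda$ form a hyperfinite class, and $\Gamma$ is exact.
\eop

\begin{corollary}
The exact discrete group $\Gamma$ has an action on the compact operators $\cal K$ which is not amenable and lacks the approximation property, but satisfies ${\cal K}\rtimes\Gamma={\cal K}\rtimes_r\Gamma$.
\end{corollary}
\pf Let $\Gamma$ act on ${\cal K}(\ell^2\Gamma)$ by conjugation with the regular $\sigma$-representation. The two crossed products are ${\cal K}\otimes C^*(\Gamma,\sigma)$ and ${\cal K}\otimes C^*_r(\Gamma,\sigma)$, compatibly with the canonical maps. The centre of ${\cal K}^{**}$ is $\C$, so the action is not amenable [3]. By [13, 4.5], it does not have the approximation property.
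\eop

\section{Two special cases}

Both cases rest on the following lemma. It is a dynamical relative of Kirchberg's theorem that the normal and maximal norms agree on $M\otimes C^*(F)$, for $M$ a von Neumann algebra and $F$ a free group [17].

Let $V$ be a set with partial injections $\theta_s$ ($s\in S$). Let $\A$ be the universal $C^*$-algebra generated by a unital copy of $\ell^\infty(V)$ and elements $v_s$ such that
$$v_s^*v_s=1_{{\rm dom}\,\theta_s},\qquad v_sfv_s^*=f\circ\theta_s^{-1}\quad(f\in\ell^\infty(V)).$$
Functions are extended by zero where they are undefined.

\begin{lemma}\label{normal}
The representations of $\A$ which are normal on $\ell^\infty(V)$ determine its norm.
\end{lemma}
\pf Let $\A$ act on a Hilbert space. Let $E$ be a finite-dimensional subspace and $Q$ the projection onto it. Only finitely many $s$ will matter. Put $\varphi(f)=Qf|_E$. For $f\in\ell^\infty({\rm dom}\,\theta_s)$, put $\varphi_s(f)=T_s^*fT_s$, where $T_s(\xi,\xi')=\xi+v_s^*\xi'$ on $E\oplus E$. The diagonal blocks of $\varphi_s(f)$ are $\varphi(f)$ and $\varphi(f\circ\theta_s^{-1})$. The lower left block of $\varphi_s(1)$ is $Qv_s|_E$.

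Approximate these maps pointwise by bounded nets of normal completely positive maps $\psi$ and $\psi_s$. The identities for the diagonal blocks hold in the limit, weakly in $\ell^1({\rm dom}\,\theta_s;{\cal L}(E))$. Passing to convex combinations, we may assume that they hold in the limit in norm.

Write $\psi_s(\delta_z)=(A_z\ B_z)^*(A_z\ B_z)$ with $A_z,B_z:E\to E\oplus E$. Regard $J_z=\psi(\delta_z)^{1/2}$ as a map into $E\oplus0$. Polar decomposition and the Powers--St\o rmer inequality give unitaries $U_z,U'_z$ of $E\oplus E$, depending on $s$, with
$$\sum_z\|A_z-U_zJ_z\|_2^2+\|B_z-U'_zJ_{\theta_sz}\|_2^2\to0.$$
Define a normal representation $\pi$ on $\ell^2(V;E\oplus E)$ by $\pi(v_s)(\delta_z\otimes\xi)=\delta_{\theta_sz}\otimes U_z'^*U_z\xi$, using trivial unitaries for the remaining $s$. Put $J\xi=(J_z\xi)_z$.

Then $J^*\pi(a)J\to Qa|_E$ whenever $a$ is $v_s$, $v_s^*$ or a function. In each case $a^*a$ is a function. Expanding the square, we get $\|\pi(a)J\xi-Ja\xi\|\to0$ whenever $\xi$ and $a\xi$ lie in $E$. Given a polynomial $x$ in the generators and a vector $\xi$, a sufficiently large $E$ therefore gives $\|\pi(x)J\xi\|\to\|x\xi\|$ and $\|J\xi\|\to\|\xi\|$.
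\eop

\noindent{\em I. Actions on locally compact spaces.}
\par\medskip

As in [27] and [2], we let finite orbits detect the full norm at infinity. Lemma \ref{normal} allows us to do this with graphs that fit into a Cayley graph. Covers of small cancellation graphs were used as relators by Arzhantseva and Osajda (see [25]).

\begin{theorem}\label{comm}
There is a non-amenable action of a finitely generated group $G$ on a second countable locally compact Hausdorff space $M$ such that $C_0(M)\rtimes G=C_0(M)\rtimes_rG$. This action does not have the approximation property.
\end{theorem}
\pf Take finite connected $3$-regular graphs $\Theta_n$ whose girths tend to infinity and whose diameters are bounded by a fixed multiple of the girth. Pass to a subsequence. By [25, Theorem 2.7], they have a reduced labelling by a finite set $S$ such that the label of a path in $\Theta_n$ of length at least ${\rm girth}(\Theta_n)/6$ appears on no other path of $\bigsqcup_m\Theta_m$.

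Let $V$ be the set of all their vertices, and let $\theta_s$ send the end of each $s$-edge to its origin. The characteristic function $1_n$ of $\Theta_n$ is central in $\A$, and $1_n\A$ is a matrix algebra over the full $C^*$-algebra of the free group $\pi_1(\Theta_n)$. By Lemma \ref{normal},
\begin{equation}\label{sup}
\|x\|=\sup_n\|1_nx\|\qquad(x\in\A).
\end{equation}
Representations with finite image are dense in the unitary dual of a free group [20]. By compactness, there is therefore a finite connected normal cover $Z_n\to\Theta_n$ such that
\begin{equation}\label{cover}
\|1_nx\|\leq(1+1/n)\|x\|_{\ell^2(Z_n)}
\end{equation}
for all $x$ in the span of the elements $fv_w$ with $|w|\leq n$. Note that the elements $1_nx$ in question form a finite-dimensional space.

Pull the labels back to $Z=\bigsqcup Z_n$. Two paths in $Z$ with the same label, one of which lies in $Z_n$ and has length at least ${\rm girth}(\Theta_n)/6$, differ by a deck transformation. So $Z$ satisfies the graphical condition $Gr'(1/6)$. Let $G$ be generated by $S$, with the labels of the closed paths of $Z$ as relators. By [15, Lemma 2.15], each $Z_n$ embeds isometrically in the Cayley graph of $G$.

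Let $G$ act on $\Omega=G\times\mathbb N$ by $g(h,n)=(hg^{-1},n)$, and place $Z_n$ in $G\times\{n\}$. Let $D\subseteq\ell^\infty(Z)$ be the sum of $c_0(Z)$ and the pull-back of $\ell^\infty(V)$. Let $A\subseteq\ell^\infty(\Omega)$ be the $C^*$-algebra generated by the translates of $D$. The projection $p=1_Z$ is full in $A\rtimes G$.

The elements $u_s1_{{\rm dom}\,\theta_s}$ and the pulled back functions define a homomorphism from $\A$ to $p(A\rtimes G)p$; we keep the notation $v_s$. Since the embeddings are isometric, $pu_gp$ is a finite sum of terms $v_wf$, where $w$ is a geodesic word for $g$ and $f\in D$. It follows that $pA=D$, and that the elements $fv_w$ ($f\in D$) span a dense subalgebra of the corner.

We claim that the corner acts faithfully on $\ell^2(Z)$. The ideal generated by $c_0(Z)$ is $\bigoplus_n{\cal L}(\ell^2Z_n)$, so it suffices to consider a representation $\pi$ which vanishes on that ideal. Let $x$ be in the dense subalgebra. For large $m$, the part of $x$ supported on $\bigsqcup_{n\geq m}Z_n$ comes from $\A$. By (\ref{sup}) and (\ref{cover}), $\|\pi(x)\|\leq(1+1/m)\|x\|_{\ell^2(Z)}$, which proves the claim. Now $\ell^2(\Omega)$ is a sum of regular representations. So the kernel of $A\rtimes G\to A\rtimes_rG$ meets a full corner trivially, and is zero.

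The full norm of a finitely supported element is the infimum of its full norms over the separable invariant subalgebras containing its coefficients. The reduced norm does not depend on the subalgebra. Closing off in countably many steps, we obtain a separable invariant subalgebra $C_0(M)\subseteq A$ which contains $p$ and still has weak containment.

For actions on commutative algebras, the approximation property is equivalent to amenability ([13, \S4], [3, 4.9]). Suppose that the action is amenable. As $Z$ maps into a compact subset of $M$, there are a finite set $K\subseteq G$ and probability measures $m_z$ on $K$ ($z\in Z$) such that $\|sm_z-m_{sz}\|_1<1/|S|$ along every edge of $Z$.

For $\omega\in\Omega$, define $f_\omega(z)=m_z\{g:g^{-1}z=\omega\}$ on $Z_n$. These functions have sum $1$, their variations along the edges add up to less than $|Z_n|$, and each is supported on at most $|K|$ points. By the co-area formula, some non-empty level set has fewer outgoing edges than vertices. But when the girth exceeds $|K|$, this set spans a forest in a $3$-regular graph, and so has more. This is a contradiction.
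\eop

\noindent{\em II. Bundles over non-exact groups.}
\par\medskip

\begin{theorem}
Over every non-exact discrete group $G$ there is a unital saturated $C^*$-algebraic bundle with weak containment and without the approximation property.
\end{theorem}
\pf Take $V=S=G$, with $\theta_s$ the left translation by $s$. Let $B_g\subseteq\A$ be the closed span of the elements $fv_w$ for which the word $w$ represents $g$. These spaces form a unital saturated bundle $\B$, and the universal properties give $C^*(\B)=\A$.

By Lemma \ref{normal}, $\A$ has a faithful representation which is normal on $\ell^\infty(G)$. There the map $T\mapsto\sum_h\delta_hT\delta_h$ is faithful and positive. It is the identity on $B_e$ and vanishes on the other fibres. So the canonical conditional expectation of $C^*(\B)$ is faithful, which means that $C^*(\B)=C^*_r(\B)$ [12].

The semi-direct product bundle of $\ell^\infty(G)$ is a quotient of $\B$, and the approximation property passes to quotients. If $\B$ had this property, $\ell^\infty(G)\rtimes_rG$ would be nuclear by [13, 4.4]. Its subalgebra $C^*_r(G)$ would then be exact.
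\eop

\noindent{\bf References}
\par\medskip
{\small\parindent0pt
[1] F. Abadie, A. Buss and D. Ferraro, Amenability and approximation properties for partial actions and Fell bundles, arXiv:1907.03803.\par
[2] V. Alekseev and M. Finn-Sell, Non-amenable principal groupoids with weak containment, Int. Math. Res. Not. (2018), 2332--2340.\par
[3] C. Anantharaman-Delaroche, Syst\`emes dynamiques non commutatifs et moyennabilit\'e, Math. Ann. 279 (1987), 297--315.\par
[4] M. R. Bridson and A. Haefliger, {\it Metric spaces of non-positive curvature}, Springer, 1999.\par
[5] N. P. Brown and N. Ozawa, {\it $C^*$-algebras and finite-dimensional approximations}, Amer. Math. Soc., 2008.\par
[6] A. Buss, S. Echterhoff and R. Willett, Amenability and weak containment for actions of locally compact groups on $C^*$-algebras, Mem. Amer. Math. Soc. (2024), arXiv:2003.03469.\par
[7] A. Buss and D. Ferraro, $W^*$-amenability for Fell bundles over discrete groups, arXiv:2512.16524.\par
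[8] A. Buss and J. Kranz, On groupoids beyond partial actions, inner amenability, and models for Kirchberg algebras, arXiv:2604.17921.\par
[9] J. Deng and G. Tian, Property A and the identification of the maximal and reduced uniform Roe algebras, arXiv:2611.20074.\par
[10] G. Elek, Uniform local amenability implies Property A, Proc. Amer. Math. Soc. 149 (2021), arXiv:1912.00806.\par
[11] D. B. A. Epstein et al., {\it Word processing in groups}, Jones and Bartlett, 1992.\par
[12] R. Exel, Amenability for Fell bundles, J. Reine Angew. Math. 492 (1997), 41--73.\par
[13] R. Exel and C.-K. Ng, Approximation property of $C^*$-algebraic bundles, Math. Proc. Cambridge Philos. Soc. 132 (2002), 509--522. (Numbering as in the 1999 preprint.)\par
[14] B. Fu, K. Li and J. Zhang, Quasi-locality and weak containment for Roe algebras, arXiv:2611.21255.\par
[15] D. Gruber and A. Sisto, Infinitely presented graphical small cancellation groups are acylindrically hyperbolic, Ann. Inst. Fourier 68 (2018), 2501--2552.\par
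[16] P. de la Harpe, Groupes hyperboliques, alg\`ebres d'op\'erateurs et un th\'eor\`eme de Jolissaint, C. R. Acad. Sci. Paris 307 (1988), 771--774.\par
[17] E. Kirchberg, Commutants of unitaries in UHF algebras and functorial properties of exactness, J. Reine Angew. Math. 452 (1994), 39--77.\par
[18] M. Kotowski and M. Kotowski, Random groups and property (T): \.Zuk's theorem revisited, J. London Math. Soc. 88 (2013), 396--416.\par
[19] R. J. Lipton and R. E. Tarjan, Applications of a planar separator theorem, SIAM J. Comput. 9 (1980), 615--627.\par
[20] A. Lubotzky and Y. Shalom, Finite representations in the unitary dual and Ramanujan groups, Contemp. Math. 347 (2004), 173--189.\par
[21] M. Matsumura, A characterization of amenability of group actions on $C^*$-algebras, J. Operator Theory 72 (2014), 41--47.\par
[22] Y. Ollivier, Sharp phase transition theorems for hyperbolicity of random groups, Geom. Funct. Anal. 14 (2004), 595--679.\par
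[23] Y. Ollivier, {\it A January 2005 invitation to random groups}, Ensaios Matem\'aticos 10, 2005.\par
[24] A. Yu. Ol'shanskii, On residualing homomorphisms and $G$-subgroups of hyperbolic groups, Internat. J. Algebra Comput. 3 (1993), 365--409.\par
[25] D. Osajda, Small cancellation labellings of some infinite graphs and applications, Acta Math. 225 (2020), 159--191.\par
[26] N. Ozawa and Y. Suzuki, On characterizations of amenable $C^*$-dynamical systems and new examples, Selecta Math. 27 (2021), article 92.\par
[27] R. Willett, A non-amenable groupoid whose maximal and reduced $C^*$-algebras are the same, M\"unster J. Math. 8 (2015), 241--252.\par}

\end{document}
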